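\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumptions}{Hypothesis}[section]
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cS{\mathcal S}
\def\ve{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Global null controllability for fully nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $u_t=F(D^2u)$ in any space dimension, where $F$ is uniformly elliptic and need be neither convex nor differentiable. We show that every continuous initial datum can be driven to zero in any time, by a control acting on the boundary or in an arbitrarily thin neighborhood of it. We first prove estimates for two linear equations, with constants depending only on the ellipticity. We then linearize the equation along suitable layered solutions, which can be joined to zero by one-dimensional controls.
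\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge1$, be a bounded open set and let $T>0$. This paper concerns the control system
\begin{equation}\label{1}
\begin{cases}
u_t=F(D^2u) &\text{in } Q:=(0,T)\times\Omega,\\
u=h &\text{on } \Sigma:=[0,T]\times\partial\Omega,\\
u(0,\cdot)=u_0 &\text{in }\Omega.
\end{cases}
\end{equation}
Here $u$ is the state, $h$ is the control and $F$ is a uniformly elliptic function of the Hessian with $F(0)=0$. The main examples are the Isaacs operators
\[
F(M)=\inf_\beta\sup_\alpha\tr(A^{\alpha\beta}M),\qquad \lambda\,\mathrm{Id}\le A^{\alpha\beta}\le\Lambda\,\mathrm{Id},
\]
for which $u$ is the value of a stochastic game and $h$ is the payoff at the exit from $\Omega$. They include the Bellman operators of this type and the extremal operators of Pucci. We ask whether, for every $u_0$ and every $T$, some control gives $u(T,\cdot)=0$.

For the heat equation the answer is positive. This was proved in one dimension in \cite{fr}, for controls on the whole boundary in \cite{littman} among others, and for arbitrary control regions in \cite{fi}, \cite{lr}. Much is also known when the nonlinearity is of lower order (see, for example, \cite{fz}, \cite{gl}, \cite{pz} and the recent papers \cite{cubic}, \cite{slight}).

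When the nonlinearity is in the {\it principal part}, the available results are mostly local. Quasilinear equations with smooth coefficients and small data are treated in \cite{beceanu} in one dimension and in \cite{fltm}, \cite{klz}, \cite{lz} in several dimensions; the difficulty of the global problem is pointed out in \cite{fltm}. For gradient dependent diffusions, \cite{cl} gives approximate null controllability, and null controllability in some particular cases. As far as we know, no null controllability theorem was available for the equations of Pucci, Bellman or Isaacs, even for small data or large times.

Indeed, the usual methods do not apply to \eqref{1}. The operators above are positively homogeneous, so that small data are no easier than large ones, and they have no derivative at $0$ unless they are linear. Solutions need not be of class $C^2$, see \cite{nv}. One can write the equation as a linear one, but its coefficients are then only measurable, and unique continuation may fail already for H\"older continuous coefficients, see \cite{kmiller}, \cite{plis}.

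We prove that {\it uniform ellipticity alone is sufficient}. For every $T\in(0,1]$ and every $u_0\in C(\bar\Omega)$ there is a continuous control such that the viscosity solution of \eqref{1} vanishes at time $T$, and
\begin{equation}\label{cost}
\|h\|_\infty\le e^{C\Theta(T)}\|u_0\|_\infty,\qquad \Theta(T):=\frac1T\Big(1+\log\frac1T\Big)^2
\end{equation}
(Theorem \ref{main}). For every $F$ the cost is at least $e^{c/T}$ as $T\to0$, so \eqref{cost} is sharp up to the logarithmic factor in $\Theta$. We also obtain null controllability by a source located in any neighborhood of $\partial\Omega$, and approximate controllability to any continuous target. Unlike the local results quoted above, ours do not allow an arbitrary control region: that problem remains open for \eqref{1}.

The proof follows the principle of Coron's return method \cite{coron}, namely, to leave the origin and come back. We use the {\it layered solutions}
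\[
\bar u(t,x)=\tfrac12Mx\cdot x+t\,\nu\cdot x+\phi(\nu\cdot x),
\]
whose Hessian runs along the rank-one line $M+\R\,\nu\otimes\nu$. The main observation is that small perturbations of $\bar u$ feel only the integrals of $F$ along parallel lines. For most $(M,\nu)$ these integrals are smoother than $F$. Hence the equation can be linearized at $\bar u$ with an error of power type, although $F$ is only Lipschitz continuous. The linearized coefficients are rough, but they depend on one variable only, and this is enough to control them. Moreover, $\bar u$ can be joined to $0$ by $n+1$ one-dimensional moves. In this way we reduce the state by a factor $\eta$ at a cost which is polynomial in $1/\eta$, and a time iteration as in \cite{lr}, \cite{lmiller} concludes.

Several tools come from other works. Rank-one directions play the same role as in the theory of laminates \cite{muller}. The smoothing argument is that of the averaging lemmas \cite{glps}, and the corrector is in the spirit of \cite{evans}. The sideways Cauchy problem is used as in \cite{gl}, \cite{mrr}. In one dimension we need coefficients which are rough also in time, a case not covered by \cite{ae}, \cite{mrr}. We treat it with the determinants of Karlin and McGregor \cite{km}, the trace formula for volumes \cite{temam} and a greedy selection as in \cite{greedy}. The maximum principle for determinants of solutions, together with a choice of the initial datum outside the domain, is also used in \cite{cubic} for the cubic heat equation.

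In Section \ref{sec2} we recall the facts we need on viscosity solutions. Section \ref{sec3} contains the two linear estimates; the second one is proved in the Appendix. In Section \ref{sec4} we join the layered solutions to zero and we linearize along them. The controllability theorems are stated and proved in Section \ref{sec5}.

As for the notation, $c$ and $C$ stand for positive {\em universal} constants, i.e.\ depending only on $n,\lambda,\Lambda$, unless otherwise stated; their value may change at each occurrence. We write $B_R$ for the ball of radius $R$ centered at $0$, $B:=B_1$, and $\|\cdot\|_X$ for the supremum norm on a set $X$.

\section{Well posedness results}\label{sec2}

Let $\cS$ be the space of real symmetric $n\times n$ matrices, with the scalar product $M:N=\tr(MN)$. The following assumption is in force throughout the paper.

\begin{Assumptions}\label{H}
The function $F:\cS\to\R$ satisfies $F(0)=0$, and there exist $0<\lambda\le\Lambda$ such that
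\[
\lambda\tr P\le F(M+P)-F(M)\le\Lambda\tr P\qquad\text{for all }M,P\in\cS,\ P\ge0.
\]
\end{Assumptions}

In particular, $F$ is Lipschitz continuous with constant $\sqrt n\Lambda$. By a {\it solution} we mean a viscosity solution which is continuous up to the boundary, and similarly for sub- and supersolutions. Solutions on consecutive time intervals which agree at the common endpoint form a solution. The next statements are classical: see \cite{cil} for (i), \cite{cil}, \cite{ckls} for (ii), and \cite{wang} for the Krylov--Safonov estimate (iii).

\begin{Theorem}\label{wp}
Let $\Psi\in C(\bar Q\times\R)$ be bounded and nondecreasing in the last variable, and consider $u_t-F(D^2u)+\Psi(t,x,u)=0$ in $Q$.
\begin{itemize}
\item[(i)] A subsolution which lies below a supersolution on the parabolic boundary lies below it in $\bar Q$.
\item[(ii)] If $\Omega$ is of class $C^2$, then every continuous function on the parabolic boundary is the trace of a solution.
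\item[(iii)] Let $\Psi=0$, $\Omega=B_2$ and $T\le1$. If $u$ is a solution and $U$ is a smooth solution, then $[u(T)-U(T)]_{C^\alpha(\bar B)}\le CT^{-1}\|u-U\|_Q$, where $\alpha\in(0,1)$ is universal.
\end{itemize}
\end{Theorem}

Thus \eqref{1} has at most one solution. To find a control it is enough to construct a solution of $u_t=F(D^2u)$ with the required initial and final values, and to take its trace on $\Sigma$. The next lemma allows us to work with approximate solutions.

\begin{Lemma}\label{shadow}
Let $U$ be smooth on $[t_1,t_2]\times\bar B_R$, with $|U_t-F(D^2U)|\le\ve$, and let $u_1\in C(\bar B_R)$. Then there exists a solution of $u_t=F(D^2u)$ on this cylinder with $u(t_1)=u_1$ and
\[
\|u(t)-U(t)\|_{B_R}\le\|u_1-U(t_1)\|_{B_R}+\ve(t-t_1).
\]
\end{Lemma}
\begin{proof}
Take the solution equal to $U+u_1-U(t_1)$ on the parabolic boundary, and compare it with $U\pm\big(\|u_1-U(t_1)\|_{B_R}+\ve(t-t_1)\big)$.
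\end{proof}

For a function $f$ on a Euclidean space, $f_\sigma$ denotes its convolution with a standard even, nonnegative mollifier of radius $\sigma$.

\begin{Remark}\label{red}
Hypothesis \ref{H} is preserved by rotations of $\R^n$. It is also preserved when $u$ is multiplied by $r>0$, which replaces $F$ with $rF(\cdot/r)$. Finally, $F_\sigma-F_\sigma(0)$ satisfies Hypothesis \ref{H} and differs from $F$ by at most $C\sigma$. By Theorem \ref{wp}, solutions of the two equations on $[0,T]\times\bar B$ with the same data differ by at most $C\sigma T$. Hence, whenever a positive error is allowed, we may assume that $F$ is smooth, provided that the constants are universal.
\end{Remark}

\section{Estimates for linear equations}\label{sec3}

In this section the coefficients are smooth, but no constant depends on their derivatives.

\paragraph{The one-dimensional case}
Set $I:=(-2,4)$ and let $a\in C^\infty([0,T]\times\bar I)$ satisfy $\lambda\le a\le\Lambda$. Denote by $S_a(t,s)$, or $S(t,s)$, the evolution operator of
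\[
w_t=a(t,y)w_{yy}\quad\text{in }I,\qquad w=0\quad\text{on }\partial I.
\]
It is a contraction for the supremum norm and for the norm $\|w\|_1:=\|w_y\|_{L^2}$ of $H^1_0(I)$. We write $\|\cdot\|_{-1}$ for the dual norm on $H^{-1}(I)$.

\begin{Theorem}\label{oneD}
Let $T\in(0,1]$ and $\ell\ge\Theta(T)$. There exist functions $g_1,\dots,g_m\in C_c^\infty(2,3)$, independent of $a$, with disjoint supports and values in $[0,1]$, having the following property. For every $w_0\in H^1_0(I)$ there is $\gamma\in\R^m$ such that
\[
\max_i|\gamma_i|\le e^{C\ell}\|w_0\|_1,\qquad
\Big\|S(T,0)\Big(w_0+\sum_i\gamma_ig_i\Big)\Big\|_I\le e^{-\ell}\|w_0\|_1 .
\]
\end{Theorem}

\paragraph{Proof of Theorem \ref{oneD}}
Let $k\ge256/T$ be an integer, to be chosen at the end, and set
\[
m:=2k,\qquad \varrho_0:=\frac1{8k},\qquad d:=k^{-8},\qquad \ve:=2e^{-\lambda k^2T/24}.
\]
Let $y_i:=2+(i-\frac12)/m$. Choose $g_i$ supported in $|y-y_i|<2\varrho_0$, with $0\le g_i\le1$, $|g_i'|\le Ck$ and $g_i=1$ on $|y-y_i|\le\varrho_0$. Put $w_i(t):=S(t,0)g_i$, so that $w_i\ge0$ and $\sum_iw_i\le1$.

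\begin{Lemma}\label{det}
\begin{itemize}
\item[(i)] If $t>0$, $i_1<\dots<i_j$ and $x_1<\dots<x_j$ belong to $I$, then $\det[w_{i_p}(t,x_q)]_{p,q}>0$.
\item[(ii)] Let $s\in[1/k,2/k]$ and $x_1<\dots<x_m$. If the intervals $(x_i-d,x_i+d)$ are disjoint and contained in $I$, then $\det[w_p(s,x_q)]_{p,q}\ge k^{-Ck^2}$.
\end{itemize}
\end{Lemma}
\begin{proof}
The determinant $D$ in (i) solves $D_t=\sum_qa(t,x_q)\partial_{x_q}^2D$ in the simplex $\{-2<x_1<\dots<x_j<4\}$ and vanishes on its boundary. Since the supports of the $g_i$ are ordered, $D(0,x)=\prod_qg_{i_q}(x_q)$. The strong maximum principle gives (i).

To prove (ii), let $\varrho>0$ be such that $\varrho^2$ is affine on $[0,s]$, $\varrho(0)=\varrho_0$ and $\varrho(s)=d$. Define $\vartheta(t)\in[0,1]$ and $\xi_i(t)$ by
\[
\varrho=\vartheta\varrho_0+(1-\vartheta)d,\qquad \xi_i=\vartheta y_i+(1-\vartheta)x_i.
\]
The intervals $I_i(t):=(\xi_i-\varrho,\xi_i+\varrho)$ are ordered, disjoint and contained in $I$, because this is true for $t=0$ and $t=s$. Moreover,
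\[
|\varrho\xi_i'|+|\varrho\varrho'|\le\frac{3(\varrho_0+d)}s+\frac{\varrho_0^2}{2s}\le1 .
\]
The function $\Phi(z):=(1-z^2)^2$ satisfies $a\Phi''-|\Phi'|\ge-C_*\Phi$ on $[-1,1]$ for all $a\in[\lambda,\Lambda]$, with $C_*$ universal, since the left-hand side is positive near $\pm1$. Hence
\[
b_i(t,y):=\exp\Big(-C_*\int_0^t\varrho^{-2}\Big)\,\Phi\Big(\frac{y-\xi_i(t)}{\varrho(t)}\Big)
\]
satisfies $\partial_tb_i\le a\,\partial_y^2b_i$ for $y\in I_i(t)$. The tensor product of the $b_i$ is then a subsolution of the equation of $D$, with $j=m$, in the moving box $\prod_iI_i(t)$. It vanishes on the lateral boundary and it is at most $1=D$ for $t=0$. By the maximum principle,
\[
D(s,x_1,\dots,x_m)\ge\exp\Big(-mC_*\int_0^s\varrho^{-2}\Big),
\]
and $\int_0^s\varrho^{-2}=2s(\varrho_0^2-d^2)^{-1}\log(\varrho_0/d)\le Ck\log k$.
\end{proof}

Now let $\varphi_T$ be a signed measure on $I$ of total variation at most $1$, so that $\|\varphi_T\|_{-1}\le2$. For $s<T$ the function $\varphi(s):=S(T,s)^*\varphi_T$ is a smooth solution of the adjoint problem
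\begin{equation}\label{adj}
\varphi_s+(a\varphi)_{yy}=0\quad\text{in }I,\qquad\varphi=0\quad\text{on }\partial I.
\end{equation}
In terms of the scalar product of $H^{-1}(I)$,
\begin{equation}\label{energy}
(\varphi_s,f)_{-1}=\int_Ia\varphi f\,dy\qquad\text{for all }f\in L^2(I).
\end{equation}
By the {\it volume} of a finite family in a Hilbert space we mean the square root of its Gram determinant.

\begin{Lemma}\label{few}
There exists a solution $\psi$ of \eqref{adj} such that, for all $s\in[0,T/2]$, the function $\psi(s)$ changes sign at most $k$ times, $\|\psi(s)\|_{-1}\le2$ and $\|\varphi(s)-\psi(s)\|_{-1}\le\ve$.
\end{Lemma}
\begin{proof}
Let $V(s)$ be the volume in $H^{-1}(I)$ of $k$ solutions of the form $S(T,s)^*\delta_{x_i}$; clearly $V\le2^k$. Where $V>0$, let $f_1,\dots,f_k$ be an orthonormal basis of their span. By \eqref{energy} and the min-max principle,
\[
\frac{d}{ds}\log V=\sum_{i=1}^k\int_Iaf_i^2\,dy\ge\lambda\sum_{i=1}^k\Big(\frac{\pi i}6\Big)^2\ge\frac{\lambda k^3}{12}.
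\]
Hence $V(T/2)\le\ve^k$.

The set $\mathcal K:=\{S(T,T/2)^*\delta_x:x\in\bar I\}$ is compact in $H^{-1}(I)$. Choose $k$ of its elements one after the other, each at the largest possible distance $d_i$ from the span of the previous ones. Then $d_1\ge\dots\ge d_k$ and $d_1\cdots d_k\le\ve^k$, so $d_k\le\ve$. Thus all of $\mathcal K$ lies within distance $\ve$ of the span $X$ of the first $k-1$ elements. The same is true for $\varphi(T/2)=\int S(T,T/2)^*\delta_x\,d\varphi_T(x)$.

Let $\psi(T/2)$ be the orthogonal projection of $\varphi(T/2)$ on $X$. The two bounds hold at $T/2$, and for smaller $s$ by contraction. Finally, $\psi$ is generated by a combination of at most $k-1$ Dirac masses. Approximating these by narrow bumps, we obtain the bound on the sign changes from Sturm's theorem, which states that their number does not increase along the evolution (see \cite{angenent}).
\end{proof}

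We can now prove the observability inequality.

\begin{Proposition}\label{obs}
One has
\[
\|\varphi(0)\|_{-1}\le k^{Ck}\Big(\sum_{i=1}^m\Big|\int_I\varphi(0)g_i\,dy\Big|+\ve\Big).
\]
\end{Proposition}
\begin{proof}
Since $\|g_i\|_1\le Ck$, it is enough to prove the inequality for the function $\psi$ of Lemma \ref{few}, and we may assume $\|\psi(0)\|_{-1}\ge\ve$. Then $\log\|\psi(s)\|_{-1}$ increases by at most $\lambda k^2/24$ on $[1/k,2/k]\subset[0,T/2]$. By \eqref{energy}, at some time $s$ in this interval
\[
\|\psi(s)\|_{L^2}^2\le\frac{k^3}{24}\|\psi(s)\|_{-1}^2\le k^3\|\psi(s)\|_{L^1}^2 .
\]
Thus the probability measure $d\mu:=|\psi(s)|\,dy/\|\psi(s)\|_{L^1}$ satisfies $\mu(Y)\le k^{3/2}|Y|^{1/2}$ for all Borel sets $Y$. Consider the points $x\in I^m$ for which the intervals $(x_i-d,x_i+d)$ are not disjoint or not contained in $I$. Their $\mu^{\otimes m}$-measure is at most $m^2k^{3/2}(4d)^{1/2}=8k^{-1/2}\le\frac12$. By the Cauchy--Binet formula and Lemma \ref{det}(ii),
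\[
\det\Big[\int w_p(s)w_q(s)\,d\mu\Big]=\frac1{m!}\int\big(\det[w_p(s,x_q)]\big)^2d\mu^{\otimes m}\ge k^{-2C_1k^2}
\]
with $C_1$ universal. So the functions $w_i(s)$, whose norms in $L^2(\mu)$ are at most $1$, have volume at least $k^{-C_1k^2}$.

As long as possible, remove from this family an element whose distance from the span of the other remaining ones is less than $k^{-C_1k}$. The bound on the volume shows that this cannot be done $k$ times. We are left with a set $\mathcal I$ of at least $k+1$ indices such that
\begin{equation}\label{indep}
\Big\|\sum_{i\in\mathcal I}\gamma_iw_i(s)\Big\|_{L^2(\mu)}\ge k^{-C_1k}\max_{i\in\mathcal I}|\gamma_i|\qquad\text{for all }\gamma.
\end{equation}

There are $j\le k$ points $x_1<\dots<x_j$ of $I$ such that $\psi(s,y)\prod_q(y-x_q)$ does not change sign. Choose $j+1$ indices in $\mathcal I$, and let $W(y)$ be the determinant of the corresponding functions $w_i(s)$ at the points $x_1,\dots,x_j,y$. By Lemma \ref{det}(i), $W(y)\prod_q(y-x_q)>0$ for $y\in I\setminus\{x_1,\dots,x_j\}$. After a normalization, $W=\sum_{i\in\mathcal I}\gamma_iw_i(s)$ with $\max|\gamma_i|=1$. Then $|W|\le1$ and $\psi(s)W$ does not change sign. By duality and \eqref{indep},
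\[
\Big|\sum_i\gamma_i\int_I\psi(0)g_i\,dy\Big|=\Big|\int_I\psi(s)W\,dy\Big|
\ge\|\psi(s)\|_{L^1}\int W^2d\mu\ge\tfrac12k^{-2C_1k}\|\psi(0)\|_{-1}.\qedhere
\]
\end{proof}

To complete the proof of Theorem \ref{oneD}, let $\|w_0\|_1=1$ and let $C$ be the constant of Proposition \ref{obs}. In $C_0(I)$ consider the closed convex set
\[
\Big\{S(T,0)\sum_i\gamma_ig_i+f\ :\ |\gamma_i|\le k^{Ck},\ \|f\|_I\le k^{Ck}\ve\Big\}.
\]
By Proposition \ref{obs}, no measure separates $-S(T,0)w_0$ strictly from this set. So $-S(T,0)w_0$ belongs to it, by the Hahn--Banach theorem.

It remains to choose $k$. Set $b:=\sqrt{\ell T}\ge1+\log(1/T)$ and $k:=\lceil Ab/T\rceil$, with $A\ge256$. Then $\log k\le(2+\log2A)b$, whence
\[
k\log k\le2A(2+\log2A)\,\ell,\qquad k^2T\ge A^2\ell .
\]
For a large universal $A$ we get $k^{Ck}\ve\le e^{-\ell}$ and $k^{Ck}\le e^{C'\ell}$. \qed

\paragraph{The case of coefficients depending on one variable}
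Write $x=(x',y)\in\R^{n-1}\times\R$, and set $K:=[-1,1]^n$, $\T:=\R/2\pi\mathbb Z$. We consider
\begin{equation}\label{lay}
w_t=a(y):D^2w,\qquad a\in C^\infty(\T;\cS),\quad\lambda\,\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}.
\end{equation}
For a time interval $J$, define
\[
\|w\|_{*,J}:=\max\big\{\|\partial_{t,x'}^\beta\partial_y^jw\|_{J\times K}\ :\ |\beta|\le4,\ j\le2\big\}.
\]

\begin{Theorem}\label{layered}
Let $T\in(0,1]$ and $\ell\ge1/T$. Let $w$ be the periodic solution of \eqref{lay} with initial datum $w_0\in C^\infty(\T^n)$, $|w_0|\le1$. Then $\|w\|_{*,[t,1]}\le Ct^{-C}$ for all $t\in(0,1)$. Moreover, there exists a smooth solution $W$ of \eqref{lay} on $[T/2,T]\times K$ such that
\[
\|W(T/2)-w(T/2)\|_K+\|W(T)\|_K\le e^{-\ell},\qquad\|W\|_{*,[T/2,T]}\le e^{C\ell}.
\]
\end{Theorem}
The proof is postponed to the Appendix.

\section{Layered solutions and linearization}\label{sec4}

In this section $F$ is smooth. Given $M\in\cS$ with $|M|\le1$ and a unit vector $\nu$, define $\phi\in C^\infty(\R)$ by $F(M+\phi''(y)\,\nu\otimes\nu)=y$ and $\phi(0)=\phi'(0)=0$. Then $|\phi''(y)|\le C(1+|y|)$, and
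\begin{equation}\label{ubar}
\bar u(t,x):=\tfrac12Mx\cdot x+t\,\nu\cdot x+\phi(\nu\cdot x)
\end{equation}
solves $\bar u_t=F(D^2\bar u)$ in $\R\times\R^n$.

\paragraph{Joining a layered solution to zero}
We first transfer Theorem \ref{oneD} to the equation
\begin{equation}\label{beta}
v_t=\beta(v_{yy}),\qquad\beta\in C^\infty(\R),\quad\lambda\le\beta'\le\Lambda.
\end{equation}

\begin{Proposition}\label{nl1}
Let $T\in(0,1]$ and $\ell\ge\Theta(T)$. Let $z$ be a smooth solution of \eqref{beta} on $[0,T]\times\bar I$, let $v_0\in C^\infty(\bar I)$ and set $D:=\|v_0-z(0)\|_{C^1(\bar I)}$. Then there exists a smooth solution $v$ of \eqref{beta} on $[0,T]\times[-1,1]$ with
\[
v(0)=v_0,\qquad|v(T)-z(T)|\le Ce^{-\ell}D,\qquad|v-z|\le e^{C\ell}D .
\]
\end{Proposition}
\begin{proof}
Fix $\zeta\in C_c^\infty(I)$ equal to $1$ on $[-1,1]$ and put $w_0:=\zeta(v_0-z(0))$. With the $g_i$ of Theorem \ref{oneD}, let $v^\gamma$ be the solution of \eqref{beta} with
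\[
v^\gamma(0)=z(0)+w_0+\sum_i\gamma_ig_i,\qquad v^\gamma=z\ \text{ on }\partial I.
\]
This solution exists and is smooth, and $v^\gamma_{yy}$ depends continuously on $\gamma$ in the supremum norm. Indeed, $V=v^\gamma_{yy}$ is obtained by solving $V_t=(\beta'(V)V_y)_y$ with $V=z_{yy}$ on $\partial I$, a uniformly parabolic problem whose data are smooth and compatible to all orders (see \cite[Chapter V]{lsu}).

The difference $v^\gamma-z$ solves $w_t=a^\gamma w_{yy}$, where
\[
a^\gamma:=\int_0^1\beta'\big(z_{yy}+s(v^\gamma-z)_{yy}\big)\,ds\in[\lambda,\Lambda].
\]
Let $\Gamma$ be the cube $\max|\gamma_i|\le e^{C\ell}\|w_0\|_1$ given by Theorem \ref{oneD}. To each $\gamma\in\Gamma$ associate the set of those $\gamma'\in\Gamma$ for which
\[
\Big\|S_{a^\gamma}(T,0)\Big(w_0+\sum_i\gamma_i'g_i\Big)\Big\|_I\le e^{-\ell}\|w_0\|_1.
\]
This set is convex, and it is nonempty by Theorem \ref{oneD}. The map has closed graph, since the energy estimate gives $\|S_a(T,0)f-S_{\tilde a}(T,0)f\|_1\le C\|a-\tilde a\|_\infty\|f\|_1$. By Kakutani's theorem there is a fixed point $\gamma$, and the restriction of $v^\gamma$ to $[-1,1]$ has the required properties.
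\end{proof}

\begin{Corollary}\label{join}
Let $[t_1,t_2]\subset[0,1]$ have length $(n+1)\tau$, let $\ell\ge\Theta(\tau)$, and let $(U_1,U_2)$ be either $(0,\bar u)$ or $(\bar u,0)$. For every $u_1\in C(\bar B)$ there exists a solution of $u_t=F(D^2u)$ on $[t_1,t_2]\times\bar B$ with $u(t_1)=u_1$ and
\[
\|u(t_2)-U_2(t_2)\|_B\le\|u_1-U_1(t_1)\|_B+Ce^{-\ell},\qquad|u|\le\|u_1-U_1(t_1)\|_B+e^{C\ell}.
\]
\end{Corollary}
\begin{proof}
Let $M=\sum_{i=1}^n\mu_i\,\nu_i\otimes\nu_i$ be a spectral decomposition, and let $M_j$ be the sum of its first $j$ terms. Set
\[
P_j:=\tfrac12M_jx\cdot x+tF(M_j)\quad(0\le j\le n),\qquad P_{n+1}:=\bar u,\qquad\nu_{n+1}:=\nu.
\]
For $1\le j\le n+1$, the function $P_{j-1}+v(t,\nu_j\cdot x)$ is a solution whenever $v$ solves \eqref{beta} with
\[
\beta(s)=F(M_{j-1}+s\,\nu_j\otimes\nu_j)-F(M_{j-1}).
\]
Both $P_{j-1}$ and $P_j$ have this form, with $v(t)$ universally bounded in $C^1(\bar I)$ for $t\in[0,1]$. By Proposition \ref{nl1}, in time $\tau$ a smooth solution bounded by $e^{C\ell}$ leads in $\bar B$ from either of them to within $Ce^{-\ell}$ of the other. Since $P_0=0$, it suffices to apply Lemma \ref{shadow} $n+1$ times.
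\end{proof}

\paragraph{Linearization along a layered solution}
The next theorem replaces the differentiability of $F$. Observe that the layered solution is chosen according to the size $\rho$ of the perturbation.

\begin{Theorem}\label{lin}
There exist universal constants $\delta,\rho_0\in(0,1)$ with the following property. For every $\rho\in(0,\rho_0]$ one can find $\bar u$ as in \eqref{ubar} and, in orthonormal coordinates such that $y=\nu\cdot x$, a matrix $a(y)$ as in \eqref{lay}, for which the following holds. If $w$ is a smooth solution of \eqref{lay} on $J\times K$ and $\|w\|_{*,J}\le\rho$, then there is a smooth function $U$ such that
\[
|U-\bar u-w|+|U_t-F(D^2U)|\le C\rho^{1+\delta}\qquad\text{on }J\times K.
\]
\end{Theorem}

Pointwise we only know that $|F-F_\sigma|\le C\sigma$. The proof rests on the fact that integration along a suitable rank-one line gains a power of $\sigma$.

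\begin{Lemma}\label{xray}
Let $\delta_0:=(2\dim\cS+6)^{-1}$, $R\ge1$ and $\sigma\in(0,1]$. There exist $M\in\cS$ with $|M|\le1$ and a unit vector $\nu$ such that
\[
\Big|\int_0^s(F-F_\sigma)(M+N+s'\nu\otimes\nu)\,ds'\Big|\le C\sigma^{1+\delta_0}\qquad\text{for }|N|\le\sigma,\ |s|\le R,
\]
where $C$ may depend also on $R$.
\end{Lemma}
\begin{proof}
Let $f$ be the product of $F$ and a fixed cut off function equal to $1$ on $|M|\le R+5$. Then $f$ has compact support and Lipschitz constant at most $C$, and we may replace $F$ with $f$. For $|s|\le R+1$ set
\[
X_\nu(M,s):=\int_0^s(f-f_\sigma)(M+s'\nu\otimes\nu)\,ds'.
\]
Since the mollifier is even, the Fourier transform of $X_\nu$ in $M$ satisfies
\[
|\widehat{X_\nu}(\Xi,s)|\le C\,\frac{\min(1,\sigma^2|\Xi|^2)}{1+|\Xi\nu\cdot\nu|}\,|\hat f(\Xi)|
\le C\,\frac{(\sigma|\Xi|)^{5/4}}{1+|\Xi\nu\cdot\nu|}\,|\hat f(\Xi)|,\qquad\Xi\in\cS.
\]
Diagonalize $\Xi$ and integrate first along an eigenvector whose eigenvalue has the largest modulus. This shows that $\{x\in B_2:|\Xi x\cdot x|\le4b\}$ has measure at most $C(b/|\Xi|)^{1/2}$ for every $b>0$. By homogeneity, the same bound holds for $\{\nu\in\mathbb S^{n-1}:|\Xi\nu\cdot\nu|\le b\}$. Therefore
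\[
\int_{\mathbb S^{n-1}}\frac{d\nu}{(1+|\Xi\nu\cdot\nu|)^2}\le C\int_0^\infty\frac{(b/|\Xi|)^{1/2}}{(1+b)^3}\,db\le C|\Xi|^{-1/2},
\]
and Plancherel's theorem yields
\[
\int_{\mathbb S^{n-1}}\int_{\cS}|X_\nu(M,s)|^2\,dM\,d\nu\le C\sigma^{5/2}\|\nabla f\|_{L^2}^2\le C\sigma^{5/2}.
\]
Averaging over $|M|\le1$ and $\nu$, we find a pair $(M,\nu)$ for which the function $Y(N,s):=\sigma^{-1}X_\nu(M+\sigma N,s)$ satisfies
\[
\int_{|N|\le2}\int_{|s|\le R+1}Y^2\,ds\,dN\le C\sigma^{1/2}.
\]
Now $Y$ and its Lipschitz constant are bounded by $C$. If $|Y|=b$ at a point with $|N|\le1$, $|s|\le R$, then $|Y|\ge b/2$ on a ball of radius $cb\le1$. Hence $b^{\dim\cS+3}\le C\sigma^{1/2}$, that is, $b\le C\sigma^{\delta_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
Define $\delta$, $\sigma$ and $\kappa$ by
\[
1+4\delta=\frac{1+\delta_0}{1+\delta_0/2},\qquad\rho=\sigma^{1+\delta_0/2},\qquad\kappa=\rho^{1+\delta},
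\]
so that
\begin{equation}\label{scales}
\sigma^{1+\delta_0}=\rho^2/\sigma=\rho^{1+4\delta}.
\end{equation}
Take $(M,\nu)$ from Lemma \ref{xray} with $R:=(2+3\sqrt n\Lambda)/\lambda$. Rotate the coordinates so that $y=\nu\cdot x$, and put $E:=\nu\otimes\nu$.

As a first step we solve the equation for $u_{yy}$. Consider pairs $Z=(N,q)$, where $q\in\R$ and $N\in\cS$ has $N_{nn}=0$. Define $G(y,Z)$ and $G^\sigma(y,Z)$ by
\[
F(M+N+G\,E)=y+q,\qquad F_\sigma(M+N+G^\sigma E)=y+q.
\]
By implicit differentiation, $|D_ZG|+|D_ZG^\sigma|\le C$ and $|D_Z^2G^\sigma|\le C/\sigma$. Also, $\phi''(y)=G(y,0)$. For a smooth function $v$ let $Z[v]:=(D^2v-v_{yy}E,\,v_t)$. By Hypothesis \ref{H}, the function $U=\bar u+v$ satisfies
\begin{equation}\label{res}
|U_t-F(D^2U)|\le\Lambda\,\big|G(y,0)+v_{yy}-G(y,Z[v])\big|.
\end{equation}
Set $a(y):=DF_\sigma(M+G^\sigma(y,0)E)$, so that $\lambda\,\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$. Outside $[-1,1]$ we modify $a$ by a convex combination with $\lambda\,\mathrm{Id}$, in order to make it periodic. For $|y|\le1$ we have $D_ZG^\sigma(y,0)Z=(q-a:N)/a_{nn}$. Thus \eqref{lay} reads
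\begin{equation}\label{wyy}
w_{yy}=D_ZG^\sigma(y,0)\,Z[w].
\end{equation}

Next, we estimate the remainder
\[
\mathcal R(y,Z):=G(y,Z)-G(y,0)-D_ZG^\sigma(y,0)Z.
\]
Let $|y|\le1$ and $|Z|\le\sigma$. Consider the strictly convex functions
\[
P(s):=\int_0^sF(M+N+s'E)\,ds',\qquad\tilde P(s):=\int_0^sF_\sigma(M+N+s'E)\,ds'.
\]
Their Legendre transforms satisfy $(P^*)'(y+q)=G(y,Z)$ and $(\tilde P^*)'(y+q)=G^\sigma(y,Z)$. For $|p|\le2$ the suprema defining $P^*(p)$ and $\tilde P^*(p)$ are attained in $[-R,R]$. Hence Lemma \ref{xray} gives $|P^*-\tilde P^*|\le C\sigma^{1+\delta_0}$ on $[-2,2]$, and so
\[
\Big|\int_0^y(G-G^\sigma)(y',Z)\,dy'\Big|\le C\sigma^{1+\delta_0}.
\]
Using this bound at $Z$ and at $0$, together with Taylor's formula for $G^\sigma$, we get
\begin{equation}\label{weak}
\Big|\int_0^y\mathcal R(y',Z)\,dy'\Big|\le C\Big(\sigma^{1+\delta_0}+\frac{|Z|^2}\sigma\Big).
\end{equation}

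Finally, we construct a corrector. Let $\mathcal R_\kappa$ be the mollification of $\mathcal R$ in the variable $Z$; then $|\mathcal R_\kappa-\mathcal R|\le C\kappa$. Put $H(y,Z):=\int_0^y\mathcal R_\kappa(y',Z)\,dy'$. If $\rho_0$ is small, then $|Z[w]|+\kappa\le C\rho\le\sigma$ on $J\times K$. By \eqref{scales} and \eqref{weak},
\begin{equation}\label{DH}
|D_Z^jH(y,Z[w])|\le C\rho^{1+4\delta}\kappa^{-j},\qquad0\le j\le3.
\end{equation}
Define $\chi$ on $J\times K$ by
\[
\chi_{yy}=\mathcal R_\kappa(y,Z[w]),\qquad\chi=\chi_y=0\ \text{ for }y=0.
\]
Since $\partial_yH=\mathcal R_\kappa$ and $H(0,\cdot)=0$,
\[
\chi_y=H(y,Z[w])-\int_0^yD_ZH(y',Z[w])\,\partial_yZ[w]\,dy'.
\]
The functions $Z[w]$ and $\partial_yZ[w]$, and their derivatives of order at most two in $(t,x')$, are bounded by $C\rho$. Differentiate the last formula at most twice in $(t,x')$. Each resulting term contains $D_Z^jH$, with $j\le3$, multiplied by $j$ such factors. By \eqref{DH}, it is at most $C\rho^{1+4\delta}(\rho/\kappa)^3=C\kappa$. One more integration in $y$ gives
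\[
|\chi|+|Z[\chi]|\le C\kappa .
\]
For $v:=w+\chi$ we deduce from \eqref{wyy} that
\[
G(y,0)+v_{yy}=G(y,Z[w])+(\mathcal R_\kappa-\mathcal R)(y,Z[w])=G(y,Z[v])+O(\kappa).
\]
In view of \eqref{res}, $U:=\bar u+w+\chi$ has the required properties.
\end{proof}

\section{Controllability of nonlinear equations}\label{sec5}

We start with an intermediate result, in which the state is made small at a polynomial cost.

\begin{Proposition}\label{inter}
There exists a universal constant $C_0$ such that, for all $T\in(0,1]$, $\ell\ge\Theta(T)$ and $u_0\in C(\bar B)$, the equation $u_t=F(D^2u)$ has a solution on $[0,T]\times\bar B$ with
\[
u(0)=u_0,\qquad\|u(T)\|_B\le e^{-\ell}\|u_0\|_B,\qquad|u|\le e^{C_0\ell}\|u_0\|_B.
\]
\end{Proposition}
\begin{proof}
Let $\tau:=T/(2n+4)$ and $\eta:=e^{-\ell}$. Since $1\le\Theta(\tau)\le C\Theta(T)$ and $\ell$ can be replaced with a universal multiple of itself, it is enough to obtain
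\[
\|u(T)\|_B\le C\eta\|u_0\|_B,\qquad|u|\le\eta^{-C}\|u_0\|_B
\]
when $\ell\ge\Theta(\tau)$. In this case $\eta\le1/\ell\le\tau$. The case $u_0=0$ is trivial. By Remark \ref{red}, we may assume that $F$ is smooth and that $\|u_0\|_B=r:=\eta^A$, where $A$ is a large universal constant, fixed in Step 3.

Apply Theorem \ref{lin} with $\rho:=r^{1-\delta/4}$. For $A$ large we have $\rho\le\rho_0$ and
\begin{equation}\label{small}
\rho^{1+\delta}\le r^{1+\delta/2}\le\eta r.
\end{equation}
Set $t_1:=(n+1)\tau$, $t_2:=t_1+\tau$ and $t_3:=t_2+\tau$.

{\it Step 1: reaching $\bar u$.} Corollary \ref{join}, with $(A+1)\ell$ in place of $\ell$, gives $u$ on $[0,t_1]$ with
\[
\|u(t_1)-\bar u(t_1)\|_B\le r+C\eta r\le C_2r,
\]
where $C_2$ does not depend on $A$.

{\it Step 2: gaining regularity.} Extend $u(t_1)-\bar u(t_1)$ continuously to $\bar B_2$ with the same bound, and apply Lemma \ref{shadow} on $[t_1,t_2]\times\bar B_2$ with $U=\bar u$. By Theorem \ref{wp}(iii), on $\bar B$ we have
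\[
u(t_2)=\bar u(t_2)+C_2r\,v_0,\qquad|v_0|\le1,\qquad[v_0]_{C^\alpha(\bar B)}\le C/\eta.
\]
Extend $v_0$ to a function supported in $B_2$ with bounds of the same form, and mollify it at the scale $\eta^{2/\alpha}$. We obtain $w_0\in C^\infty(\T^n)$ with
\[
|w_0|\le1,\qquad\|w_0-v_0\|_B\le C\eta,\qquad|D^2w_0|\le C\eta^{-4/\alpha}.
\]

{\it Step 3: removing the perturbation.} Let $w$ be the periodic solution of \eqref{lay} with datum $w_0$, the matrix $a$ being that of Theorem \ref{lin}. Set $t_0:=\eta^{1+4/\alpha}<\tau$ and $T':=\tau+t_0$. By the maximum principle, $|w(t_0)-w_0|\le Ct_0\|D^2w_0\|_\infty\le C\eta$. Let $W$ be given by Theorem \ref{layered} for $T'$ and $\ell$. Then
\[
C_2\big(\|w\|_{*,[t_0,T'/2]}+\|W\|_{*,[T'/2,T']}\big)\le\eta^{-C_3},
\]
where $C_3$ does not depend on $A$. We require $A\ge4C_3/\delta$, so that $r\eta^{-C_3}\le\rho$.

Translate $[t_0,T']$ onto $[t_2,t_3]$, and apply Theorem \ref{lin} to $C_2rw$ on the first part of this interval and to $C_2rW$ on the second. By \eqref{small}, we get two approximate solutions with residual at most $C\eta r$. Up to errors $C\eta r$ on $\bar B$, the first starts from $u(t_2)$, the second starts where the first ends, and the second ends at $\bar u(t_3)$. Two applications of Lemma \ref{shadow} continue $u$ up to $t_3$, with
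\[
\|u(t_3)-\bar u(t_3)\|_B\le C\eta r.
\]

{\it Step 4: returning to zero.} Since $T-t_3=(n+1)\tau$, Corollary \ref{join}, again with $(A+1)\ell$, continues $u$ up to $T$, with $\|u(T)\|_B\le C\eta r$.

In all four steps $|u|\le\eta^{-C}=\eta^{-C-A}r$, and the proof is complete.
\end{proof}

We are ready for the main result. In the rest of this section the constants may depend also on $\Omega$ and $\omega$.

\begin{Theorem}\label{main}
Assume Hypothesis $\ref{H}$ and let $\Omega\subset\R^n$ be a bounded open set. For every $T>0$ and every $u_0\in C(\bar\Omega)$ there exists $h\in C(\Sigma)$ such that \eqref{1} has a unique solution $u\in C(\bar Q)$, and
\[
u(T,x)=0\qquad\text{for all }x\in\bar\Omega.
\]
Moreover, if $T\le1$, the control can be chosen so that
\begin{equation}\label{decay}
\|u(t)\|_\Omega\le\exp\Big(C\Theta(T)-\frac c{T-t}\Big)\|u_0\|_\Omega,\qquad0\le t<T.
\end{equation}
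In particular, \eqref{cost} holds.
\end{Theorem}
\begin{proof}
Since $0$ is a solution, we may assume $T\le1$. Extend $u_0$, with the same norm, to a ball $\bar B_R\supset\Omega$ with $R\ge1$. The scaling $u\mapsto R^{-2}u(R^2t,Rx)$ preserves the equation, so we may assume $\Omega=B$.

Define $q\in(0,1)$ by $q^{-3}-1=(C_0+1)^{-1}$, and set, for $j\ge0$,
\[
t_j:=(1-q^j)T,\qquad T_j:=t_{j+1}-t_j=q^jT_0,\qquad\ell_j:=q^{-3j}\Theta(T_0).
\]
From $1+j\log(1/q)\le q^{-j}$ we get $\ell_j\ge\Theta(T_j)$. Apply Proposition \ref{inter} successively on the intervals $[t_j,t_{j+1}]$, with $\ell=\ell_j$. Since $\sum_{i<j}\ell_i=(C_0+1)(\ell_j-\ell_0)$, for $t\in[t_j,t_{j+1}]$ we find
\[
\|u(t)\|_B\le\exp\Big(C_0\ell_j-\sum_{i<j}\ell_i\Big)\|u_0\|_B=\exp\big((C_0+1)\ell_0-\ell_j\big)\|u_0\|_B.
\]
Here $\ell_0\le C\Theta(T)$ and $\ell_j\ge1/T_j\ge q/(T-t)$, which gives \eqref{decay}. Hence $u$ extends continuously by $0$ at $t=T$, and we take $h:=u|_\Sigma$.
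\end{proof}

\begin{Remark}
The factor $1/T$ in $\Theta$ cannot be improved, for any $F$. Indeed, suppose that $[-d,d]^n\subset\Omega$, $u_0\equiv1$ and $u(T)=0$. For $s>0$ set
\[
b(t,x):=2e^{\Lambda s^2t-sd}\sum_{i=1}^n\cosh(sx_i).
\]
Then $b\ge1$ on $\Sigma$, $D^2b\ge0$ and $b_t=\Lambda\Delta b$. Thus $1-(1+\|h\|_\infty)b$ is a subsolution lying below $u$. Evaluating at $(T,0)$ with $s=d/(2\Lambda T)$, we obtain $1+\|h\|_\infty\ge\frac1{2n}e^{d^2/(4\Lambda T)}$.
\end{Remark}

\begin{Remark}
Every polynomial $P$ of degree at most two can be reached exactly, and the condition $F(0)=0$ is only a normalization. Indeed, $u-P-(t-T)F(D^2P)$ solves the equation associated with $F(D^2P+\cdot)-F(D^2P)$.
\end{Remark}

We now pass to controls acting inside $\Omega$. Since solutions need not have second derivatives, we use the cut off function to build barriers, instead of multiplying the solution by it.

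\begin{Theorem}\label{interior}
Assume Hypothesis $\ref{H}$. Let $\Omega$ be bounded and of class $C^2$, and let $\omega\subset\Omega$ be an open set such that $\Omega\setminus\omega$ is compact. For every $T>0$ and every $u_0\in C(\bar\Omega)$ vanishing on $\partial\Omega$ there exists $f\in C(\bar Q)$, vanishing for $x\in\Omega\setminus\omega$, such that the solution of
\[
u_t=F(D^2u)+f\ \text{ in }Q,\qquad u=0\ \text{ on }\Sigma,\qquad u(0)=u_0
\]
satisfies $u(T)=0$. If $T\le1$, one can take $\|f\|_Q\le e^{C\Theta(T)}\|u_0\|_\Omega$.
\end{Theorem}
\begin{proof}
The control constructed below vanishes at the final time, so we may assume $T\le1$. Let $U$ be the solution given by Theorem \ref{main}. By \eqref{decay}, $|U|\le D(T-t)^2$ with $D:=e^{C\Theta(T)}\|u_0\|_\Omega$. Take a smooth $\zeta:\R^n\to[0,1]$ equal to $1$ on $\partial\Omega$ and to $0$ on $\Omega\setminus\omega$, and set
\[
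b:=D(T-t)^2\zeta^3,\qquad p:=|b_t|+\sqrt n\Lambda|D^2b|.
\]
The function $p$ is continuous and vanishes wherever $b$ does. Define
\[
\Psi(t,x,s):=p\,\max\Big\{-1,\min\Big\{1,\frac{s-U}b\Big\}\Big\}\quad\text{if }b(t,x)>0,
\]
and $\Psi:=0$ otherwise. Then $\Psi$ is continuous, bounded and nondecreasing in $s$. Let $u$ solve $u_t-F(D^2u)+\Psi(t,x,u)=0$ with $u=0$ on $\Sigma$ and $u(0)=u_0$.

Since $\Psi(t,x,U\pm b)=\pm p$, the function $U+b$ is a supersolution of this equation and $U-b$ is a subsolution. Moreover, $U-b\le u\le U+b$ on the parabolic boundary. By comparison, $|u-U|\le b$ in $\bar Q$, whence $u(T)=0$. It suffices to take $f:=-\Psi(t,x,u)$.
\end{proof}

Finally, every continuous state can be approached.

\begin{Theorem}\label{approx}
Assume Hypothesis $\ref{H}$ and let $\Omega$ be a bounded open set. For all $T,\ve>0$ and $u_0,u_1\in C(\bar\Omega)$ there exists $h\in C(\Sigma)$ such that \eqref{1} has a solution with $\|u(T)-u_1\|_\Omega\le\ve$.
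\end{Theorem}
\begin{proof}
As before, we may take $\Omega=B$. By Theorem \ref{main}, applied on $[0,T/2]$, we may take $u_0=0$, and by Remark \ref{red} we may take $F$ smooth. Polynomials are dense in $C(\bar B)$ and are spanned by the powers of linear forms. So we may also assume that $u_1=\sum_{j=1}^Jf_j(\nu_j\cdot x)$, with $|\nu_j|=1$ and $f_j\in C_c^\infty(I)$. Below, $C'$ denotes constants which depend on $J$ and on the $f_j$.

Let $z_j$ solve \eqref{beta} in $I$ with $\beta(s)=F(s\,\nu_j\otimes\nu_j)$, initial datum $f_j$ and zero boundary values. By comparison, $|z_j(\tau)-f_j|\le C'\tau$. For small $\tau$, Proposition \ref{nl1} with $\ell$ large gives a solution $v_j$ with $v_j(0)=0$ and $|v_j(\tau)-f_j|\le C'\tau$ on $[-1,1]$. Since $F$ is Lipschitz continuous, the function
\[
U:=\sum_{i<j}f_i(\nu_i\cdot x)+v_j(t,\nu_j\cdot x)
\]
satisfies $|U_t-F(D^2U)|\le C'$, however large $v_j$ may be. We keep $u=0$ until $T-J\tau$ and then apply Lemma \ref{shadow} to these $J$ functions in turn. The final error is at most $C'\tau$.
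\end{proof}

\section{Appendix}

\paragraph{Proof of Theorem \ref{layered}}
Let $a'$ be the upper left block of $a$ of size $n-1$, and let $b:=(a_{in})_{i<n}$. Expand $w=\sum_{\xi\in\mathbb Z^{n-1}}w_\xi(t,y)e^{i\xi\cdot x'}$. Then
\begin{equation}\label{mode}
\partial_tw_\xi=L_\xi w_\xi,\qquad L_\xi f:=a_{nn}f''+2i(b\cdot\xi)f'-(a'\xi\cdot\xi)f.
\end{equation}
For $f\in H^2(\T)$ put $X:=(i\xi f,f')$. In the space $L^2(\T,dy/a_{nn})$ we have
\[
-\mathrm{Re}\,\langle L_\xi f,f\rangle=\int_\T\frac{aX\cdot\bar X}{a_{nn}}\,dy\ge c\int_\T|X|^2dy,\qquad
|\mathrm{Im}\,\langle L_\xi f,f\rangle|\le C\int_\T|X|^2dy.
\]
Hence $e^{zL_\xi}$ is holomorphic in a universal sector around the positive axis, where its norm is at most $e^{-c|z||\xi|^2}$. By interpolation, we also have
\[
\|f\|_{C^1(\T)}\le C\|f\|_{H^2}\le C\big(\|L_\xi f\|_{L^2}+(1+|\xi|^2)\|f\|_{L^2}\big).
\]
Combining this with Cauchy's estimate for $\partial_tw_\xi$, we find a universal $\vartheta\in(0,1/16)$ such that
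\begin{equation}\label{analytic}
\|w_\xi(z)\|_{C^1(\T)}\le Ct^{-1}e^{-ct|\xi|^2}\qquad\text{for }t\in(0,1],\ |z-t|\le2\vartheta t.
\end{equation}
Time derivatives are bounded by Cauchy's estimate, and $\partial_y^2w_\xi$ by \eqref{mode}. Summing over $\xi$, we get $\|w\|_{*,[t,1]}\le Ct^{-C}$.

Next, we solve \eqref{mode} sideways. Write $L_\xi f=zf$ as a first order system for $(f,f')$, and let $\mathcal E(y,z)=\sum_j\mathcal E_j(y)z^j$ be its fundamental matrix, with $\mathcal E(0,z)=\mathrm{Id}$. Gronwall's lemma, applied to $(1+|\xi|+\sqrt{|z|})|f|+|f'|$, gives $|\mathcal E|\le Ce^{C(|\xi|+\sqrt{|z|})}$ for $|y|\le1$. By Cauchy's estimate on $|z|=j^2$,
\[
|\mathcal E_j(y)|\le C^{j+1}e^{C|\xi|}/(j!)^2 .
\]
For $t\in[T/2,T]$ let $\mathcal D_t$ be the disc $|z-t|\le\vartheta T$. Let $g$ be a $\mathbb C^2$-valued function, holomorphic near the union of these discs. Then the series $\sum_j\mathcal E_j(y)g^{(j)}(t)$ converges. Its sum is $(v,v_y)$, where $v=:\mathcal L_\xi g$ is a smooth solution of \eqref{mode} with Cauchy data $g$ at $y=0$. Moreover,
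\begin{equation}\label{side}
|\partial_t^p\partial_y^j\mathcal L_\xi g(t,y)|\le e^{C(|\xi|+1/T)}\|g\|_{\mathcal D_t},\qquad p\le4,\ j\le2,\ |y|\le1,
\end{equation}
where for $j=2$ we have used the equation.

Let $g_\xi(t):=(w_\xi,\partial_yw_\xi)(t,0)$. By \eqref{analytic}, $\|g_\xi\|_{\mathcal D_t}\le C/T$. We claim that $w_\xi=\mathcal L_\xi g_\xi$. The difference $v$ is holomorphic in time and has zero Cauchy data. Thus $v=\mathcal V\partial_tv=\mathcal V^j\partial_t^jv$ for all $j$, where $\mathcal V$ is the Volterra operator inverting $L_\xi$ with zero data at $y=0$. Its kernel is bounded by $C_\xi|y-y'|$, so $\|\mathcal V^j\|\le C_\xi^j/(2j)!$. Letting $j\to\infty$, we get $v=0$.

Since $T\ell\ge1$, by \eqref{analytic} we can fix a universal $A$ such that
\begin{equation}\label{high}
\sum_{|\xi|>A\ell}\|w_\xi(T/2)\|_\T\le C\ell\sum_{|\xi|>A\ell}e^{-cA|\xi|}\le\tfrac12e^{-\ell}.
\end{equation}
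For the remaining modes we use the entire cut off function
\[
\theta(z):=\frac1{\sqrt\pi}\int_0^\infty\exp\Big[-\Big(s+A'\sqrt\ell\,\Big(\frac zT-\frac34\Big)\Big)^2\Big]ds,\qquad A'\ge1.
\]
It satisfies $\theta(z)+\theta(3T/2-z)=1$. Since $\vartheta<1/16$, we have
\[
\|\theta\|_{\mathcal D_t}\le e^{A'^2\ell},\qquad\|\theta\|_{\mathcal D_T}=\|1-\theta\|_{\mathcal D_{T/2}}\le e^{-A'^2\ell/32}.
\]
Define
\[
W:=\mathrm{Re}\sum_{|\xi|\le A\ell}e^{i\xi\cdot x'}\mathcal L_\xi(\theta g_\xi),
\]
which solves \eqref{lay} on $[T/2,T]\times K$. By \eqref{side} and \eqref{high},
\[
\|W(T/2)-w(T/2)\|_K+\|W(T)\|_K\le\tfrac12e^{-\ell}+e^{C\ell-A'^2\ell/32},\qquad\|W\|_{*,[T/2,T]}\le e^{(C+A'^2)\ell},
\]
with $C$ independent of $A'$. A large universal $A'$ gives the result. \qed

\begin{thebibliography}{99}

\bibitem{ae} G. Alessandrini, L. Escauriaza, {\it Null-controllability of one-dimensional parabolic equations}, ESAIM Control Optim. Calc. Var. 14 (2008), 284--293.

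\bibitem{angenent} S. Angenent, {\it The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{beceanu} M. Beceanu, {\it Local exact controllability of the diffusion equation in one dimension}, Abstr. Appl. Anal. (2003), 793--811.

\bibitem{greedy} P. Binev, A. Cohen, W. Dahmen, R. DeVore, G. Petrova, P. Wojtaszczyk, {\it Convergence rates for greedy algorithms in reduced basis methods}, SIAM J. Math. Anal. 43 (2011), 1457--1472.

\bibitem{cl} N. C\^indea, G. Lacour, {\it Null controllability of quasilinear parabolic equations with gradient dependent coefficients}, arXiv:2304.08022.

\bibitem{coron} J.-M. Coron, {\it Control and Nonlinearity}, American Mathematical Society, 2007.

\bibitem{cil} M. G. Crandall, H. Ishii, P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

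\bibitem{ckls} M. G. Crandall, M. Kocan, P.-L. Lions, A. \'Swi\c{e}ch, {\it Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations}, Electron. J. Differential Equations (1999), No. 24.

\bibitem{evans} L. C. Evans, {\it The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 359--375.

\bibitem{fr} H. O. Fattorini, D. L. Russell, {\it Exact controllability theorems for linear parabolic equations in one space dimension}, Arch. Rational Mech. Anal. 43 (1971), 272--292.

\bibitem{fltm} E. Fern\'andez-Cara, J. L\'imaco, Y. Thamsten, D. Menezes, {\it Local null controllability of a quasi-linear system and related numerical experiments}, arXiv:2608.19023.

\bibitem{fz} E. Fern\'andez-Cara, E. Zuazua, {\it Null and approximate controllability for weakly blowing up semilinear heat equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 583--616.

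\bibitem{fi} A. V. Fursikov, O. Yu. Imanuvilov, {\it Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{glps} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, {\it Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{gl} Y.-J. L. Guo, W. Littman, {\it Null boundary controllability for semilinear heat equations}, Appl. Math. Optim. 32 (1995), 281--316.

\bibitem{km} S. Karlin, J. McGregor, {\it Coincidence probabilities}, Pacific J. Math. 9 (1959), 1141--1164.

\bibitem{klz} M. Kumar, X. Liu, X. Zhang, {\it Quantitative linear approximation for controllability of quasi-linear parabolic equations}, arXiv:2609.04969.

\bibitem{lsu} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, {\it Linear and Quasilinear Equations of Parabolic Type}, American Mathematical Society, 1968.

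\bibitem{lr} G. Lebeau, L. Robbiano, {\it Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{littman} W. Littman, {\it Boundary control theory for hyperbolic and parabolic partial differential equations with constant coefficients}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978), 567--580.

\bibitem{lz} X. Liu, X. Zhang, {\it Local controllability of multidimensional quasi-linear parabolic equations}, SIAM J. Control Optim. 50 (2012), 2046--2064.

\bibitem{mrr} P. Martin, L. Rosier, P. Rouchon, {\it Null controllability of one-dimensional parabolic equations by the flatness approach}, SIAM J. Control Optim. 54 (2016), 198--220.

\bibitem{kmiller} K. Miller, {\it Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

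\bibitem{lmiller} L. Miller, {\it A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465--1485.

\bibitem{muller} S. M\"uller, {\it Variational models for microstructure and phase transitions}, in Lecture Notes in Math. 1713, Springer, 1999, 85--210.

\bibitem{nv} N. Nadirashvili, S. Vl\u{a}du\c{t}, {\it Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{plis} A. Pli\'s, {\it On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{pz} A. Porretta, E. Zuazua, {\it Null controllability of viscous Hamilton--Jacobi equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 301--333.

\bibitem{temam} R. Temam, {\it Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

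\bibitem{wang} L. Wang, {\it On the regularity theory of fully nonlinear parabolic equations: I}, Comm. Pure Appl. Math. 45 (1992), 27--76.

\bibitem{cubic} {\it Small-time global exact controllability to trajectories for the one-dimensional cubic heat equation}, preprint, arXiv:2612.36364.

\bibitem{slight} {\it Small-time global null-controllability of slightly superlinear heat equations beyond the $3/2$-barrier}, preprint, arXiv:2612.28706.

\end{thebibliography}

\end{document}
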